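\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\eps{\epsilon}
\def\ga{\gamma}
\def\Ga{\Gamma}
\def\ka{\kappa}
\def\la{\lambda}
\def\Si{\Sigma}
\def\tits{\partial_{T}}
\def\geo{\partial_{\infty}}
\def\<{\langle}
\def\>{\rangle}
\def\cF{\mathcal F}
\def\cC{\mathcal C}
\def\cH{\mathcal H}
\def\pr{\operatorname{pr}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}

\begin{document}

\title{Ideal symmetric sets and rank rigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a locally compact, geodesically complete CAT(0) space. We show, without any group action, that a non-trivial closed symmetric set at infinity forces $X$ to be a symmetric space, a Euclidean building or a product. We then prove the Rank Rigidity Conjecture for all $X$ which satisfy the duality condition.
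\end{abstract}

\maketitle

\section{Introduction}

\subsection{The main result}
By a {\em Hadamard space} we mean a locally compact, geodesically complete CAT(0) space $X$ with more than one point. We call $X$ a {\em higher rank model} if it is a Riemannian symmetric space of rank at least $2$, a Euclidean building of dimension at least $2$, or a non-trivial metric product. A set $A\subset\geo X$ is {\em symmetric} if, whenever one end of a geodesic line belongs to $A$, so does the other. It is {\em non-trivial} if $\emptyset\neq A\neq\geo X$.

By work of Eberlein \cite{Eb} and the Berger--Simons holonomy theorem, a Hadamard manifold with a non-trivial closed symmetric set at infinity is a higher rank model. No isometries enter this argument. For singular spaces, Stadler \cite{St4} obtained the same conclusion when the isometry group is cocompact. We remove this assumption.

\begin{introthm}\label{thmA}
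A Hadamard space whose ideal boundary contains a non-trivial closed symmetric subset is a higher rank model.
\end{introthm}

Neither the space nor its Tits boundary is assumed to have finite dimension.

\subsection{Applications to rigidity}
Let $\Ga$ be any group of isometries of $X$. Points $\xi^\pm\in\geo X$ are {\em dual} if $\ga_n^{\pm1}x\to\xi^\pm$ for some sequence $(\ga_n)$ in $\Ga$. The {\em duality condition} asks that the two ends of every line be dual. A line has {\em rank 1} if it bounds no flat half-plane, and it is {\em $\Ga$-periodic} if it is an axis of an element of $\Ga$.

\begin{introthm}[Rank Rigidity]\label{thmB}
Let $\Ga$ be a group of isometries of a Hadamard space $X$ which satisfies the duality condition. Then $X$ contains a $\Ga$-periodic rank 1 geodesic or is a higher rank model.
\end{introthm}

For manifolds this is the theorem of Ballmann \cite{Ba85} and Burns--Spatzier \cite{BS}, in the form given by Eberlein--Heber \cite{EH}. Ballmann \cite[p.~7]{Ba} divided its extension to singular spaces into three problems: to define a rank under the duality condition, to prove rigidity when this rank is at least $2$, and to verify the duality condition for geometric actions. Ontaneda and Ricks \cite{OR} solved the first and stated the second as the CAT(0) Rank Rigidity Conjecture. Theorem~\ref{thmB} proves this conjecture. The closest earlier result is in \cite{St4}, where $X$ is assumed in addition to be cocompact and to have a relatively compact open set in its Tits boundary. For other partial results see \cite{BB95,BB00,CS,Ri,St1,St2,St3}.

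The following was shown in \cite{St4} for geometric actions of groups of finite Morse rank.

\begin{introthm}\label{thmC}
A Hadamard space whose isometry group satisfies the duality condition is a finite product of a Euclidean space, spaces with a periodic rank 1 geodesic, and irreducible symmetric spaces and Euclidean buildings of higher rank.
\end{introthm}

Under the duality condition every orbit closure in $\geo X$ is minimal. For cocompact groups it suffices to know this for two antipodal points.

\begin{introthm}\label{thmD}
Let $\Ga$ act cocompactly by isometries on a Hadamard space $X$. Suppose that two points of $\geo X$ at Tits distance at least $\pi$ have minimal orbit closures. Then the conclusion of Theorem~\ref{thmB} holds.
\end{introthm}

We do not prove that every geometric action has two such points. Thus Ballmann's third problem, and the conjecture of Ballmann--Buyalo \cite{BBu} for arbitrary geometric actions, are not settled here.

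\subsection{On the proofs}
For Theorem~\ref{thmA} we start, like \cite{Ly,St2,St4}, from the submetry defined by the minimal closed symmetric sets, and we finish, like \cite{St4}, with the theorems of Lytchak and Leeb. In between, \cite{St4} translates top-dimensional flats by isometries. We have neither at our disposal. Instead we construct chambers at infinity on which Busemann functions depend linearly on their centers. These are relatives of the incompressible sets of Guralnik--Swenson \cite{GS}. Convexity then shows that $X$ splits unless each vertex of a chamber is isolated in its fiber.

Theorem~\ref{thmA} reduces Theorem~\ref{thmB} to groups acting minimally on $\geo X$. For manifolds this case is handled by the Angle Lemma \cite{EH}, \cite[Chapter~IV]{Ba}, which uses that regular geodesics form an open set. Openness fails in singular spaces \cite{OR}. We prove a substitute for the Angle Lemma along arcs of non-singular directions in a generic flat. To find such an arc we show that the singular directions lie in countably many subspaces, and that the hyperplanes responsible for them give rise to a discrete reflection group. Obtaining reflections from three half-flats is an idea from \cite{Le,St4}.

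\subsection{Organization}
Section~\ref{sec_pre} fixes notation. Sections~\ref{sec_sub} and~\ref{sec_irr} treat spaces with a symmetric set at infinity. Sections~\ref{sec_gen} and~\ref{sec_wall} are independent of these and treat minimal actions. The four theorems are proved in Section~\ref{sec_main}.

\section{Preliminaries}\label{sec_pre}

General references are \cite{Ba,BH,KL}.

\subsection{Hadamard spaces}
Distances are written $|x,y|$. Topological terms in $\geo X$ refer to the cone topology unless we say ``Tits''. We put
\[\<\xi,\eta\>_x:=\cos\angle_x(\xi,\eta),\qquad \<\xi,\eta\>:=\inf_x\<\xi,\eta\>_x=\cos\min\{|\xi,\eta|,\pi\}.\]
Points with $\<\xi,\eta\>=-1$ are {\em antipodes}. We write $b_\xi$ for a Busemann function and $P(\cdot)$ for the parallel set of a line or flat. The following facts are standard.

\begin{enumerate}
\item[(P1)] The function $\<\cdot,\cdot\>_x$ is continuous, so $\<\cdot,\cdot\>$ is upper semicontinuous. The right derivative of $b_\eta$ along a ray to $\xi$ is $-\<\xi,\eta\>_x$, and $\<\xi,\eta\>_x$ decreases to $\<\xi,\eta\>$ along this ray. If $\angle_x(\xi,\eta)=|\xi,\eta|<\pi$, then $x,\xi,\eta$ span a flat sector.
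\item[(P2)] Each link $\Si_xX$ is compact, finite-dimensional and geodesically complete, and $\log_x:\geo X\to\Si_xX$ is onto. Some link is a round sphere \cite{LN}. In particular, for directions $v,w$ there is an antipode $\hat v$ of $v$ with $\angle(v,w)+\angle(w,\hat v)=\pi$.
\item[(P3)] If $\xi_j\to\xi$ and $c$ is a line asymptotic to $\xi$, then along a subsequence $c$ is a limit of lines asymptotic to $\xi_j$. (Extend rays from far points of $c$ backwards.)
\item[(P4)] In the Euclidean cone over a CAT(1) space let $v+w$ be twice the midpoint of $v$ and $w$, and extend $\<\cdot,\cdot\>$ homogeneously. Then $\<\cdot,\zeta\>$ is concave: $\<v+w,\zeta\>\geq\<v,\zeta\>+\<w,\zeta\>$.
\item[(P5)] If $\tits X$ is a non-trivial spherical join, then $X$ is a non-trivial product \cite[Proposition~2.3.7]{KL}.
\end{enumerate}

\begin{thm}[{\cite{Ly}, \cite{Le}}]\label{thm_LL}
\leavevmode
\begin{enumerate}
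\item A finite-dimensional geodesically complete CAT(1) space with a non-trivial closed subset containing all antipodes of its points is a spherical join or a spherical building.
\item A Hadamard space whose Tits boundary is a connected thick irreducible spherical building is a symmetric space or a Euclidean building.
\end{enumerate}
\end{thm}

\subsection{Flat pairs and cells}
A pair $(\xi,\eta)$ of ideal points is {\em flat} if $\angle_x(\xi,\eta)$ does not depend on $x$. Equivalently, $b_\eta$ is affine on all rays to $\xi$. Limits of flat pairs are flat, and their angles converge. If the angle of a flat pair is $\pi$, then $X$ is the parallel set of a line. In this subsection we assume that $X$ has no factor $\R$, so a flat pair spans a unique Tits segment, which we also call flat.

A {\em cell} is a non-empty closed, Tits-convex subset of $\geo X$ in which all pairs are flat. Interior points of cells are always meant in the relative sense.

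\begin{lem}\label{lem_cell}
Let $(\xi,\eta)$ be flat and let $\zeta=\la\xi+\mu\eta$ be an interior point of $\xi\eta$.
\begin{enumerate}
\item Up to a constant, $b_\zeta=\la b_\xi+\mu b_\eta$. Hence $\<\cdot,\ka\>$ is linear on $\xi\eta$ for every $\ka\in\geo X$.
\item The pair $(\zeta,\ka)$ is flat if and only if $(\xi,\ka)$ and $(\eta,\ka)$ are flat.
\item Every triangle of perimeter less than $2\pi$ with side $\xi\eta$ is spherical. A geodesic of length $|\xi,\eta|$ which starts with $\xi\zeta$ ends at $\eta$.
\item The closed convex hull of a set in which all pairs are flat is a cell. Every cell is isometric to a compact convex subset of a finite-dimensional open hemisphere.
\item If a line $c$ is asymptotic to a point $m$ of a cell $K$, then $c$ lies in a flat $F$ of dimension $\dim K+1$ with $K\subset\geo F$. If $m$ is an interior point, then $F$ is unique.
\end{enumerate}
\end{lem}

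\begin{proof}
The point at distance $t$ on the ray $x\zeta$ is the midpoint of the points at distances $2\la t$ and $2\mu t$ on $x\xi$ and $x\eta$. Apply the CAT(0) midpoint inequality to these and a point $y$; for $y=x$ it is an equality. As $t\to\infty$ we find that $b_\zeta-\la b_\xi-\mu b_\eta$ is at most as large at $y$ as at $x$. Exchanging $x$ and $y$, and then taking asymptotic slopes, gives (1). A sum of convex functions is affine exactly if the summands are, whence (2). Item (3) follows from the linearity in (1) and the equality case of triangle comparison.

The first part of (4) follows from (2). By (1), $\<\cdot,\cdot\>$ extends to a symmetric bilinear form on the span of the Busemann functions of a cell $K$, taken modulo constants. Each vector in this span is a difference of two points of the cone over $K$, and its square is their squared distance. So $K$ is a convex subset of a unit sphere. It has no antipodal pairs, and it is compact and finite-dimensional because it embeds isometrically in $\Si_xX$.

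For (5), the rays from any point to $K$ form a flat convex cone. If $m$ is interior, the cones with tips $c(-t)$ increase to the required flat. In general, the interior case gives flats through $c(-t)$ with $K$ at infinity. They contain $c([-t,\infty))$, and we take a limit.
\end{proof}

\subsection{Dynamics at infinity}
Let $\Ga$ be a group of isometries whose limit set is $\geo X$. This holds if $\Ga$ is cocompact or satisfies the duality condition. The set $D(\xi)$ of points dual to $\xi$ is non-empty, closed and $\Ga$-invariant. As duality is a symmetric relation, $D$ is constant on minimal sets. We use three known results.

\begin{enumerate}
\item[(D1)] If $\xi,\hat\xi$ are antipodes, then $D(\xi)\subset\overline{\Ga\hat\xi}$. This is a case of $\pi$-convergence \cite[Lemma~19]{PS}, whose proof does not use discreteness.
\item[(D2)] Under the duality condition all orbit closures in $\geo X$ are minimal \cite[Proposition~III.1.9]{Ba}.
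\item[(D3)] If a rank 1 line has dual ends, then there is a $\Ga$-periodic rank 1 geodesic \cite[Lemma~III.3.2]{Ba}.
\end{enumerate}

\begin{lem}\label{lem_tri}
Suppose that two antipodes $\xi,\hat\xi$ have minimal orbit closures. Then $\Ga$ acts minimally on $\geo X$, or there is a $\Ga$-periodic rank 1 geodesic, or there is a non-trivial closed invariant set $A$ with $D(a)\subset A$ for all $a\in A$.
\end{lem}

\begin{proof}
Let $M,\hat M$ be the orbit closures. By (D1), $D\equiv\hat M$ on $M$ and $D\equiv M$ on $\hat M$. We take $A=M\cup\hat M$ unless this is all of $\geo X$. In that case either $M=\hat M$ and the action is minimal, or $M$ and $\hat M$ are disjoint. Then $|\xi,\hat\xi|=\infty$, so $\xi$ and $\hat\xi$ bound a rank 1 line, and (D3) applies.
\end{proof}

\section{Chambers at infinity}\label{sec_sub}

In this section and the next, $X$ is a Hadamard space which is not a product and has a non-trivial closed symmetric set at infinity. In particular $X\neq\R$.

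\subsection{The submetry}
We first recall the construction of \cite{Ly,St2} in the form we need. For a non-empty closed symmetric set $A$ put $f_A(\xi):=|\xi,A|$.

\begin{lem}\label{lem_f}
The function $f_A$ agrees on the two ends of any line, and for all $x\in X$
\[\cos f_A(\xi)=\max_{a\in A}\<\xi,a\>_x=\max_{a\in A}\<\xi,a\>=\sup_{a\in A}\big(-\<\xi,a\>\big).\]
In particular, $f_A$ is continuous and at most $\frac\pi2$, the homogeneous extension of $\cos f_A$ is convex, and $A$ contains all antipodes of its points.
\end{lem}

\begin{proof}
By (P2), the set of numbers $\<\xi,a\>_x$, $a\in A$, is invariant under change of sign. If $x$ lies on a line from $\hat\xi$ to $\xi$, then $\<\hat\xi,a\>_x\leq-\<\xi,a\>_x$. Hence $\max_a\<\hat\xi,a\>_x\leq\max_a\<\xi,a\>_x$, and equality holds by symmetry. Along the line the two sides are monotone in opposite senses, so they are constant. Now let $x\to\xi$ and use (P1) and the compactness of $A$.
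\end{proof}

Let $B(\xi)$ be the smallest closed symmetric set containing $\xi$. The level sets of $f_A$ are closed and symmetric, so $f_A$ is constant on each $B(\xi)$. Thus the sets $B(\xi)$ form an equidistant partition of $\tits X$. They are the {\em fibers} of a submetry $\delta:\tits X\to\Delta$, and there are at least two of them. Two points are {\em near} if they realize the distance of their fibers; the segment between them is then {\em horizontal}. By Lemma~\ref{lem_f}, near pairs are flat. We quote one result of Stadler, proved without group actions: every geodesic extension of a horizontal segment is piecewise horizontal (\cite[Propositions~4.4 and~4.6]{St2}, see \cite[Theorem~3.2]{St4}).

\begin{lem}\label{lem_S}
For each fiber $B$ there is $\eps\in(0,\frac\pi8)$ such that for all $p\in B$ the compact set $S_p:=\{q:\ |p,q|=f_B(q)=\eps\}$ has the following properties.
\begin{enumerate}
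\item Every horizontal segment from $p$ of length at most $\eps$ extends to one which ends in $S_p$. In particular $S_p\neq\emptyset$.
\item The set $H_p\subset\Si_p\tits X$ of directions to $S_p$ is $\pi$-convex.
\item If $q\in S_p$ and $p$ is the midpoint of a geodesic $q\bar q$, then $\bar q\in S_p$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $x$ such that $\Si_xX$ is a round sphere. By Lemma~\ref{lem_f}, $\delta$ factors through a submetry $\Si_xX\to\Delta$. So $\Delta$ is an Alexandrov space, and by \cite[Theorem~1.3]{KaL} there is $\eps>0$ such that a geodesic of length $\eps$ leaves $\delta(B)$ in every direction. Extending in $\Delta$ and lifting gives (1). The points near to $p$ form the set $\{\cos f_B\leq\<\cdot,p\>\}$, which is convex by Lemma~\ref{lem_f} and (P4). Together with (1) and Lemma~\ref{lem_cell}(3) this gives (2). In (3), an initial part of $p\bar q$ is horizontal by Stadler's result, and we conclude by (1) and Lemma~\ref{lem_cell}(3).
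\end{proof}

In the situation of (3) we call $\bar q$ a {\em mirror point} of $q$. By Lemma~\ref{lem_cell}(5), every line asymptotic to a point of $pq$ lies in a flat plane whose boundary contains $pq$, and hence a mirror point of $q$.

The next lemma is a variant of the splitting lemmas in \cite{Ly,BMS}.

\begin{lem}\label{lem_split}
For every non-empty closed symmetric set $A$ we have $f_A<\frac\pi2$.
\end{lem}

\begin{proof}
Otherwise $Z=\{f_A=\frac\pi2\}$ and $Z'=\{f_Z=\frac\pi2\}\supset A$ are non-empty, closed and symmetric, and $Z$ is $\pi$-convex. The numbers $\<z',z\>_x$, $z\in Z$, are non-positive and invariant under change of sign. So all pairs in $Z\times Z'$ are flat with angle $\frac\pi2$.

Let $\xi\notin Z\cup Z'$ and let $z\in Z$ be nearest to $\xi$. Extend the flat segment $z\xi$ along a round circle to a segment $zz'$ of length $\frac\pi2$. It makes an angle of at least $\frac\pi2$ with $Z$, so $z'\in Z'$ by triangle comparison. Thus every ideal point has the form $\cos\alpha\, z+\sin\alpha\, z'$. By Lemma~\ref{lem_cell}(1), the products of such points are those of the join $Z\circ Z'$. By (P5), $X$ splits, contrary to our assumption.
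\end{proof}

\subsection{Stable cells}
If a set $K$ lies in the boundary of a flat $F$, we call its image under the antipodal map of $\geo F$ an {\em opposite} of $K$. A cell is {\em stable} if all its iterated opposites are cells. Horizontal segments are stable, since their opposites are horizontal. For a stable cell $K$, let $\cC(K)$ be the set of isometric embeddings $\iota:K\to\tits X$ with stable image and $\delta\circ\iota=\delta$.

\begin{lem}\label{lem_stable}
Let $K$ be a stable cell.
\begin{enumerate}
\item Every cell $K'\subset K$ is stable.
\item If a stable cell $K'$ contains an interior point of $K$, then the closed convex hull of $K\cup K'$ is a stable cell.
\item The set $\cC(K)$ is compact, and $\{\iota(m):\iota\in\cC(K)\}=B(m)$ for all $m\in K$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Given a flat $F'$ with $K'\subset\geo F'$, apply Lemma~\ref{lem_cell}(5) to $K$ and a line of $F'$ asymptotic to an interior point of $K'$. By the uniqueness statement for $K'$, the opposite of $K'$ in $\geo F'$ lies in an opposite of $K$. Now iterate.

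(2) The hull is a cell by Lemma~\ref{lem_cell}(2),(4). Any opposite of it is the hull of two stable cells in the same position, so we can iterate.

(3) By Arzel\`a--Ascoli, a sequence in $\cC(K)$ has a subsequence $\iota_n\to\iota$. The limit preserves $\delta$ and is an isometry onto a cell. By (P3) and Lemma~\ref{lem_cell}(5), every opposite of $\iota(K)$ is a limit of opposites of cells $\iota_n(K)$. Iterating, we see that $\iota(K)$ is stable. The set of all $\iota(m)$ is therefore a closed subset of $B(m)$ containing $m$. It is symmetric by Lemma~\ref{lem_cell}(5), so it equals $B(m)$.
\end{proof}

A {\em chamber} is a maximal stable cell. The closure of an increasing union of stable cells is stable, so every stable cell lies in a chamber. A {\em vertex} is an ideal point which is not interior to any non-degenerate stable segment.

\begin{lem}\label{lem_ch}
Let $K$ be a chamber.
\begin{enumerate}
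\item If $K'$ is a stable cell and one of $K,K'$ meets the interior of the other, then $K'\subset K$. In particular $\dim K\geq1$.
\item The sets $\iota(K)$, $\iota\in\cC(K)$, are chambers and cover $\geo X$.
\item The vertices form a union of fibers. The vertices in $K$ are its extreme points.
\end{enumerate}
\end{lem}

\begin{proof}
Items (1) and (3) follow from Lemma~\ref{lem_stable}. For (2), let $\eta$ be interior to $K$. If $\iota(K)$ lies in a stable cell $K_1$, choose $\iota_1\in\cC(K_1)$ with $\iota_1\iota(\eta)=\eta$. Then $\iota_1(K_1)\subset K$ by (1). The isometric self-embedding $\iota_1\iota$ of the compact space $K$ is onto, so $\iota(K)=K_1$. Finally, every ideal point $\xi$ is near to some point $\iota(\eta)$ of $B(\eta)$, and then $\xi\in\iota(K)$ by (1).
\end{proof}

\section{Vertical geodesics and isolated vertices}\label{sec_irr}

\subsection{Vertical geodesics}
Fix a fiber $B$ and $\eps$ as in Lemma~\ref{lem_S}. Let $p\in B$, $q\in S_p$ and $|p,\xi|<\frac\pi2$. The triangle $\triangle(p,q,\xi)$ is spherical, and we put
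\[\xi[q]:=\frac{\<\xi,q\>-\cos\eps\,\<\xi,p\>}{\sin\eps}=\sin|p,\xi|\,\cos\angle_p(\xi,q).\]
By semicontinuity the maximum $N_p(\xi):=\max_{q\in S_p}\xi[q]$ exists. We call $\xi$ {\em vertical at $p$} if $N_p(\xi)=0$.

\begin{lem}\label{lem_N}
\leavevmode
\begin{enumerate}
\item For all $q\in S_p$ we have $|\xi[q]|\leq N_p(\xi)$.
\item For some $\bar q\in S_p$, the point $\xi^\circ\in\xi\bar q$ proportional to $\xi+\frac{N_p(\xi)}{\sin\eps}\,\bar q$ is vertical at $p$, and $|p,\xi^\circ|\leq|p,\xi|$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By (P2), every $x$ lies on a line with ends $q,\hat q$ such that $\<\xi,q\>_x+\<\xi,\hat q\>_x=0$. Take a plane containing this line and having $p$ at infinity. Let $q_x$ be the mirror point of $q$ in its boundary. On the plane, $\<\xi,\cdot\>_x$ is concave, homogeneous and linear on $\R q$, hence affine on all lines parallel to $q$. Thus
\[\<\xi,q\>_x+\<\xi,q_x\>_x=2\cos\eps\,\<\xi,p\>_x.\]
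Let $x\to\xi$ along a ray, and let $q'\in S_p$ be an accumulation point of $q_x$. The monotonicity in (P1) gives $\<\xi,q'\>\geq\lim\<\xi,q_x\>_x$. Hence $\xi[q']\geq-\xi[q]$.

(2) We may assume $N_p(\xi)>0$. Let $q$ attain the maximum and let $\bar q$ be a mirror point of $q$. Denote by $u,w,\bar w$ the directions from $p$ to $\xi,q,\bar q$, and put $\alpha=\angle(u,w)<\frac\pi2$. By (1) and the triangle inequality, $\angle(u,\bar w)=\pi-\alpha$. If $\alpha=0$, then $\xi^\circ=p$. Otherwise the spherical triangle $\triangle(p,\bar q,\xi)$ shows that $|p,\xi^\circ|\leq|p,\xi|$ and that the direction $u^\circ$ to $\xi^\circ$ is the midpoint of the geodesic from $w$ through $u$ to $\bar w$. So $u=\cos\alpha\,w+\sin\alpha\,u^\circ$.

Let $w'\in H_p$. For small $t>0$, the convexity of $H_p$ and the choice of $q$ give
\[\cos\alpha\,|w+tw'|\geq\<u,w+tw'\>\geq\cos\alpha+t\<u,w'\>.\]
Hence $\cos\alpha\<w,w'\>\geq\<u,w'\>\geq\cos\alpha\<w,w'\>+\sin\alpha\<u^\circ,w'\>$. Thus $N_p(\xi^\circ)\leq0$, and equality holds by (1).
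\end{proof}

\begin{lem}\label{lem_pole}
If $q\in S_p$ forms a flat pair with a mirror point $\bar q$, then the segment $q\bar q$ is stable.
\end{lem}

\begin{proof}
It suffices to show that each opposite of $q\bar q$ is flat, for it then satisfies the same hypothesis. Let it be defined by a flat $F$, and let $c\subset F$ be a line with ends $p,\hat p$. In the suspension $\tits P(c)$ write
\[q=\cos\eps\,p+\sin\eps\,w,\qquad\bar q=\cos\eps\,p+\sin\eps\,\bar w.\]
The opposite segment has ends $q'=\cos\eps\,\hat p+\sin\eps\,\bar w$ and $\bar q'=\cos\eps\,\hat p+\sin\eps\,w$, both in $S_{\hat p}$.

Given $x\in X$, take a plane through $x$ with $\hat pq'$ at infinity, and let $\tilde q$ be the mirror point of $q'$ in its boundary. The pair $(\hat p,\tilde q)$ is flat, so $\tilde q\in\geo P(c)$, say $\tilde q=\cos\eps\,\hat p+\sin\eps\,\tilde w$. From $|\tilde q,q'|=2\eps$ we get $\<\tilde w,\bar w\>=-1$. As $\<\tilde w,\cdot\>$ is linear on $q\bar q$, it follows that $\<\tilde w,w\>=1$. Hence $\tilde q=\bar q'$ and $\angle_x(q',\bar q')=2\eps$.
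\end{proof}

\begin{prop}\label{prop_vert}
Suppose that $B$ consists of vertices.
\begin{enumerate}
\item If $\xi$ is vertical at $p\in B$, then $p\xi\subset B$.
\item There is $\rho>0$ such that $p'$ is vertical at $p$ whenever $p,p'\in B$ and $|p,p'|<\rho$.
\end{enumerate}
\end{prop}

\begin{proof}
Parametrize $p\xi$ as $\xi_s$ by arclength. We first show that $\xi_s\in B$ for small $s$. If not, then for a sequence $s\to0$ the point $\xi_s$ is interior to a horizontal segment $p_sq_s$ with $p_s\in B$, $q_s\in S_{p_s}$ and $|p,p_s|\leq2s$. We may assume $q_s\to q_0$, and then $q_0\in S_p$. For any $q\in S_p$ and any mirror point $\bar q$, the function
\[\psi:=2\cos\eps\,\<\cdot,p\>-\<\cdot,q\>-\<\cdot,\bar q\>\]
is non-negative by (P4), linear on flat segments, and zero at $\xi_s$. Hence $\psi(q_s)=0$. Since $\<q_s,p\>\to\cos\eps=\<q_0,p\>$, semicontinuity gives $\psi(q_0)=0$.

Now let $q$ be a fixed mirror point of $q_0$. For arbitrary $x\in X$ choose $\bar q$ in the boundary of a plane through $x$ with $pq$ at infinity. Then $\psi(q_0)=0$ reads $\<q_0,\bar q\>=2\cos^2\eps-\cos2\eps=1$. So $\bar q=q_0$ and $\angle_x(q,q_0)=2\eps$. By Lemma~\ref{lem_pole}, $p$ is not a vertex, a contradiction.

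Next, let $b\neq b'$ be points of $B$ at distance less than $\frac\pi2$. Since $\<b',q\>\leq\cos\eps$ for $q\in S_b$, we have $N_b(b')\leq\cot\eps\,\sin^2|b,b'|$. By Lemma~\ref{lem_N}(1), $|\cos\angle_b(b',q)|\leq\cot\eps\,|b,b'|$ for all such $q$. Therefore, if $b$ lies on a geodesic from $b'$ to a point $\zeta$ with $|b,\zeta|<\frac\pi2$, then
\begin{equation}\label{eq_chord}
N_b(\zeta)\leq\cot\eps\,|b,b'|.
\end{equation}
Let $pb$ be the maximal initial part of $p\xi$ in $B$. Letting $b'\to b$ in $pb$, we see from \eqref{eq_chord} that $\xi$ is vertical at $b$. The first step, applied at $b$, shows $b=\xi$. This proves (1).

By (1), the point $\zeta^\circ$ of Lemma~\ref{lem_N}(2) always lies in $B$. Together with $f_B\leq\frac\pi2$ this yields
\begin{equation}\label{eq_fN}
f_B(\zeta)\leq\frac{\pi}{2\sin\eps}\,N_b(\zeta)\qquad\text{for } b\in B,\ |b,\zeta|<\tfrac\pi2.
\end{equation}
Suppose that $p'\in B$ is not vertical at $p$ and $|p,p'|<\eps$. Apply Lemma~\ref{lem_N}(2) at $p$ to $p'$. We obtain a point $b\in B\setminus\{p'\}$ on a segment $p'\bar q$ with $\bar q\in S_p$ and $|p,b|\leq|p,p'|$. Now \eqref{eq_chord} and \eqref{eq_fN} give $\eps=f_B(\bar q)\leq\frac{\pi\cot\eps}{\sin\eps}|p,p'|$. This proves (2).
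\end{proof}

\subsection{Isolation of vertices}

\begin{lem}\label{lem_poly}
A chamber $K$ has finitely many vertices $p_0,\dots,p_l$. Moreover:
\begin{enumerate}
\item All points of $K$ sufficiently close to $p_i$ are near to $p_i$. If $\xi$ is vertical at $p_i$, then $\<\xi,\ka\>=\<\xi,p_i\>\<p_i,\ka\>$ for all $\ka\in K$.
\item Let $\iota_n\to\iota$ in $\cC(K)$. Let $\ka_n=\sum\la_{n,i}p_i$ and $\ka=\sum\la_ip_i$ be points of $K$ with $0\leq\la_{n,i}\to\la_i$. If $\iota_n\ka_n\to\iota\ka$ in the Tits metric, then $\iota_np_j\to\iota p_j$ in the Tits metric whenever $\la_j>0$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that distinct vertices $\zeta_n\in K$ converge to $\zeta$, and put $B=B(\zeta)$. Points with $0<f_B<\eps$ are interior to horizontal segments, so $\zeta_n\in B$ for large $n$. Thus $B$ consists of vertices, and it contains $\zeta\zeta_n$ by Proposition~\ref{prop_vert}. This is absurd, as the segment is stable.

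(1) Let $\ka\in K\setminus\{p_i\}$ be close to $p_i$ and let $b\in B(p_i)$ be nearest to $\ka$. Then $\ka$ is interior to a horizontal segment from $b$. By Lemma~\ref{lem_ch}, $b$ is a vertex of $K$. It is close to $p_i$, so $b=p_i$. The formula follows for such $\ka$ from Lemma~\ref{lem_N}(1), and for all $\ka$ by linearity.

(2) We have $\sum_i\la_{n,i}\<\iota_np_i,\iota p_j\>\to\sum_i\la_i\<\iota p_i,\iota p_j\>$. By semicontinuity, the upper limit of each summand on the left is at most the corresponding summand on the right. So each summand converges, and we take $i=j$.
\end{proof}

\begin{prop}\label{prop_iso}
Every vertex is Tits-isolated in its fiber.
\end{prop}

\begin{proof}
Suppose that a vertex $p$ is not isolated in $B=B(p)$. By Proposition~\ref{prop_vert} there is $\xi\neq p$ vertical at $p$, and $p\xi\subset B$. Let $K$ be any chamber containing $p$, with vertices $p_0=p,p_1,\dots,p_l$. We claim that $\<p,p_i\>=0$ for $i\geq1$.

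View $K$ in the unit sphere of the Euclidean space which it spans. Choose an interior point $\eta\in K$ so close to $p$ that Lemma~\ref{lem_poly}(1) applies around $\eta$. The triangle $\triangle(p,\eta,\xi)$ is spherical with a right angle at $p$. For an interior point $r=\la\eta+\mu\xi$ of $\eta\xi$ put
\[\bar r:=\la\eta+\mu\<\xi,p\>p,\qquad\sigma:=\mu\sin|p,\xi|>0.\]
In this triangle we read off
\begin{equation}\label{eq_r}
|\bar r|^2+\sigma^2=1,\qquad\cos^2f_B(r)\geq\cos^2|r,p\xi|=\<\bar r,p\>^2+\sigma^2.
\end{equation}
By (P4) and Lemma~\ref{lem_poly}(1), $\<r,\cdot\>\geq\<\bar r,\cdot\>$ on $K$. These functions are linear and agree at the interior point $\eta$, so they agree on $K$.

Write $r=\iota\ka$ with $\iota\in\cC(K)$ and $\ka\in K$. Along a sequence $\mu\to0$ the maps $\iota$ converge to some $\iota_0$ with $\eta\in\iota_0(K)$, so $\iota_0(K)=K$. Replacing $\iota$ by $\iota\iota_0^{-1}$, we may assume $\iota\to\operatorname{id}$ and $\ka\to\eta$. As $\eta$ is interior, we can represent $\ka$ with all coefficients bounded away from zero. By Lemma~\ref{lem_poly}(2) and Proposition~\ref{prop_vert}(2), we can therefore fix $\mu$ such that $\ka$ is near to $p$ and each of $p_i,\iota p_i$ is vertical at the other, for all $i$.

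By linearity, $\<L\ka',\ka''\>:=\<\iota\ka',\ka''\>$ defines an endomorphism $L$ of the span of $K$, and $L\ka=\bar r$. Lemma~\ref{lem_poly}(1), applied to $K$ and $\iota(K)$, gives $Lp_i=a_ip_i=L^*p_i$ with $a_i=\<p_i,\iota p_i\>\in(0,1]$. Hence $L$ is self-adjoint. Let $\bar r_0$ be the component of $\bar r$ in the $a_0$-eigenspace. We have $|L^{-1}\bar r|=1$ and $\cos f_B(r)=\<\ka,p\>=\<\bar r,p\>/a_0$. So \eqref{eq_r} gives
\[(a_0^{-2}-1)\,|\bar r_0|^2\leq\sigma^2\leq(a_0^{-2}-1)\,\<\bar r_0,p\>^2.\]
Thus $\bar r_0$ is a multiple of $p$. But $\bar r$ is a combination of all $p_i$ with positive coefficients, and $\bar r_0$ is the partial sum over those $i$ with $a_i=a_0$. Since $p$ is extreme, $a_i\neq a_0$ for $i\geq1$. The claim follows.

Every horizontal segment from $p$ lies in a chamber, and therefore extends to a flat segment of length $\frac\pi2$. Let $Q$ be the set of endpoints of all flat segments of length $\frac\pi2$ from $p$ through $S_p$. It is closed and non-empty. A line from $z\in Q$ to a point $\hat z$ lies in a plane with $pz$ at infinity. The arc $p\hat z$ has length $\frac\pi2$ and meets $S_p$ by Lemma~\ref{lem_S}(3). By Lemma~\ref{lem_cell}(3), $\hat z\in Q$. So $Q$ is symmetric and $f_Q(p)=\frac\pi2$, contradicting Lemma~\ref{lem_split}.
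\end{proof}

\begin{prop}\label{prop_gc}
The space $\tits X$ is geodesically complete and has finite positive dimension.
\end{prop}

\begin{proof}
Let $\xi_n\to\xi$ in the Tits metric. Fix a chamber $K$ and write $\xi_n=\iota_n\ka_n$. After passing to a subsequence, Lemma~\ref{lem_poly}(2) applies with $\xi=\iota\ka$. By Proposition~\ref{prop_iso}, $\iota_np_j=\iota p_j$ for large $n$ whenever $\la_j>0$, so $\xi\in\iota_n(K)$. Hence $\xi$ forms a flat pair with every point of some Tits neighborhood.

Flat segments lie on round circles, so every geodesic can be prolonged locally, and $\tits X$ is geodesically complete. Moreover, $\log_x$ has finite fibers on each Tits-compact set. By Hurewicz's theorem, such sets have topological dimension at most $\dim\Si_xX$. By \cite[Theorem~A]{Kl} this bounds $\dim\tits X$. The dimension is positive because $\dim K\geq1$.
\end{proof}

\section{Generic flats for minimal actions}\label{sec_gen}

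\subsection{Parallel sets along a flat}
Let $F\cong\R^k$ be any flat in a Hadamard space $X$, with origin $x$. We identify $\geo F$ with the unit sphere and normalize Busemann functions to vanish at $x$. For a linear subspace $V\subset F$ we write $P(V)=V\times CS(V)$. Every $y\in X$ determines a largest subspace $V(y)$ with $y\in P(V(y))$. A unit vector $u$ lies in $V(y)$ exactly if $b_u(y)+b_{-u}(y)=0$.

The next lemma may be compared with the finiteness theorem for periodic Morse flats in \cite{St1}. It needs no symmetry.

\begin{lem}\label{lem_count}
If $y_j\to y$ and $V(y_j)\to V(y)$ in a Grassmannian, then $V(y_j)=V(y)$ for large $j$. Consequently, only countably many subspaces have the form $V(y)$.
\end{lem}

\begin{proof}
Let $u\in V(y)$ and $u'\in V(y')$ be distinct unit vectors, and put $e=\frac{u'-u}{|u'-u|}$. We claim that
\begin{equation}\label{eq_sep}
|y,y'|\geq b_e(y)+b_{-e}(y').
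\end{equation}
Let $\ell,\ell'$ be the lines starting at $y,y'$ parallel to $u,u'$. Put $R=\frac t2|u'-u|$ and $m=tu+Re=tu'-Re$. Translation in the two parallel sets gives
\[|\ell(t),m|=|y,Re|\geq R+b_e(y),\qquad|\ell'(t),m|\geq R+b_{-e}(y').\]
The points $\ell(t),\ell'(t)$ stay at constant distance from $tu,tu'$, so they subtend an angle $\pi-O(1/R)$ at $m$. Hence
\[|\ell(t),\ell'(t)|-2R\geq b_e(y)+b_{-e}(y')-O(1/R).\]
The left side is convex and bounded for $t\geq0$, thus non-increasing. This proves \eqref{eq_sep}.

If $V(y_j)\neq V(y)$ for infinitely many $j$, apply \eqref{eq_sep} to a unit vector in $V(y_j)\setminus V(y)$ and the nearest unit vector of $V(y)$. In the limit we get a unit vector $e\perp V(y)$ with $b_e(y)+b_{-e}(y)\leq0$, which is impossible. Finally, choose one point $y$ for each subspace that occurs. The pairs $(y,V(y))$ form a discrete subset of a separable metric space.
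\end{proof}

\subsection{A family of flats}
Until the end of Section~\ref{sec_wall} we assume that $\Ga$ satisfies the duality condition and acts minimally on $\geo X$. The Main Theorem of \cite{OR} provides a number $k$ such that the lines whose parallel set is a $k$-flat contain a dense $G_\delta$ subset of the space of lines. We assume $k\geq2$.

By minimality any two ideal points are dual. So for any lines $c,c'$ there are lines $c_n\to c$, elements $\ga_n\in\Ga$ and times $t_n\to\infty$ with $\ga_nc_n(t_n+\cdot)\to c'$ \cite[Lemma~III.1.1]{Ba}. By Baire's theorem we can fix a line $v$ such that $F:=P(v)$ is a $k$-flat and every line is a limit of lines $\ga_nv(t_n+\cdot)$, both with $t_n\to\infty$ and with $t_n\to-\infty$. Put $x=v(0)$ and $\xi=v(\infty)$. Note that $\xi\notin V(y)$ for $y\notin F$.

Let $\cF$ be the set of all limits of $\Ga$-translates of $F$. Every line lies in a flat of $\cF$. For $\theta\in\geo X$, let $\Phi^t_\theta$ be the $1$-Lipschitz map which moves each point the distance $t$ towards $\theta$.

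\begin{lem}\label{lem_F}
\leavevmode
\begin{enumerate}
\item For every line $c\subset G\in\cF$ there are $\ga_n\in\Ga$ and $t_n\to\infty$ with $\ga_nv(t_n+\cdot)\to c$ and $\ga_nF\to G$.
\item If a $k$-flat $G$ has $\xi$ at infinity, then $G\in\cF$, $P(G)=G$, and $|v(t),G|\to0$ as $t\to\infty$.
\item For $G\in\cF$ and $\theta\in\geo G$ there is a $1$-Lipschitz retraction $\beta:X\to G$ with $b_\theta\circ\beta=b_\theta$ such that every line asymptotic to $\theta$ lies in a flat of $\cF$ which $\beta$ maps isometrically onto $G$.
\end{enumerate}
Items (1) and (2) also hold for the reversed line $v$.
\end{lem}

\begin{proof}
If $c\subset F$ and $P(c)=F$, then $\ga_nv(t_n+\cdot)\to c$ forces $\ga_nF\to F$. By Lemma~\ref{lem_count}, such lines are dense among the lines of $F$. A diagonal argument gives (1).

Take $\ga_n,t_n$ as in (1) for $v\subset F$. For $y\in X$, the rays $t\mapsto\ga_n\Phi_\xi^{t_n+t}y$ subconverge to a line parallel to $v$, which lies in $F$. Hence $|\Phi_\xi^ty,F|\to0$. So there is a unique $\beta(y)\in F$ with $|\Phi_\xi^ty,\beta(y)+t\xi|\to0$. The map $\beta$ is a $1$-Lipschitz retraction which preserves $b_\xi$. It is isometric on $P(c)$ for every line $c$ asymptotic to $\xi$. As $P(c)$ contains a flat of $\cF$, it equals this flat. This proves (2), and (3) for $(F,\xi)$. By (1) and (P3), the general case of (3) follows on taking a limit of the maps $\ga_n\beta\ga_n^{-1}$.
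\end{proof}

The following estimate says that flats asymptotic to points close to $\theta$ are, to first order, asymptotic to $\theta$ as well.

\begin{lem}\label{lem_est}
Let $G\in\cF$, let $\theta_j\to\theta$ in $\geo G$ with $\varphi_j:=|\theta,\theta_j|>0$, and let $c_j$ be lines asymptotic to $\theta_j$. Along a subsequence there are flats $c_j\subset G_j\in\cF$ and isometries $G_j\cong G\cong\R^k$ fixing $\theta_j$ with the following property. If $z_j\in G_j$ is a bounded sequence in $X$ and $0<S_j\leq C/\varphi_j$, then the points $z_j+S_j\theta$ of $G_j$ satisfy
\[|z_j+S_j\theta,\ \Phi_\theta^{S_j}z_j|=o(S_j\varphi_j).\]
\end{lem}

\begin{proof}
Take $\beta_j$ and $G_j$ from Lemma~\ref{lem_F}(3) for $\theta_j$, and identify $G_j$ with $G$ by $\beta_j$. We may assume $\beta_j\to\beta$ locally uniformly. Normalize Busemann functions at the origin of $G$. A $1$-Lipschitz retraction onto $G$ does not increase $b_u$ for $u\in\geo G$. Hence
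\[-\<\beta,\theta\>=b_\theta\geq-\<\beta_j,\theta\>,\qquad-\<\beta_j,\theta_j\>=b_{\theta_j}\geq-\<\beta,\theta_j\>.\]
So the function $g_j:=b_\theta+\<\beta_j,\theta\>$ satisfies
\[0\leq g_j\leq\<\beta_j-\beta,\theta-\theta_j\>=o(\varphi_j)\]
on bounded sets. On $G_j$ it is convex. It is non-increasing in the direction $\theta_j$, in which $b_\theta$ has slope at most $-\cos\varphi_j$.

Write $\theta=\cos\varphi_j\,\theta_j+\sin\varphi_j\,e_j$ and $R_j=C/\sin\varphi_j\geq S_j$. Then $g_j(z_j+R_j\theta)\leq g_j(z_j+Ce_j)=o(\varphi_j)$. By convexity,
\[d_j:=g_j(z_j+S_j\theta)-g_j(z_j)\leq\frac{S_j}{R_j}\,o(\varphi_j)=o(S_j\varphi_j^2).\]
The point $z_j+S_j\theta$ has distance $S_j$ from $z_j$, and $b_\theta$ is smaller there by $S_j-d_j$. Triangle comparison with a far point of the ray from $z_j$ to $\theta$ shows that its squared distance from $\Phi_\theta^{S_j}z_j$ is at most $2S_jd_j$.
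\end{proof}

\subsection{An angle lemma}
Call $\theta\in\geo F$ {\em singular} if some line of $X$ asymptotic to $\theta$ lies in two different flats of $\cF$.

\begin{prop}\label{prop_angle}
There is $T\geq1$ such that every arc $\zeta\xi\subset\geo F$ of length at most $1/T$ without singular points has a flat pair of endpoints.
\end{prop}

\begin{proof}
Since $P(v)=F$, compactness gives $T\geq1$ such that any $k$-flat within distance $3$ of all points of $v([-T,T])$ passes within $\frac12$ of $x$. Choose $t_n\to\infty$ with $\ga_nv(t_n+\cdot)\to v$ and put $x_n=v(t_n)$. For large $n$ and every $k$-flat $G$,
\begin{equation}\label{eq_gap}
|v(t_n+t),G|\leq2\ \text{ for all }|t|\leq T\quad\Longrightarrow\quad|x_n,G|<1.
\end{equation}
Every point of $X$ lies in a flat $G_0\in\cF$ with $\zeta\in\geo G_0$. So it suffices to show $\xi\in\geo G_0$ for all such flats. Suppose this fails, and put $\rho=|x,G_0|+1$. Fix $n$ so large that \eqref{eq_gap} holds, $t_n\geq\rho T$ and $|x_n,G_0|>1$.

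\smallskip
\noindent{\em Claim 1: If $G$ is a $k$-flat with $|x,G|\leq\rho$ and $\geo G$ contains a point $\theta\in\zeta\xi$, then $|x_n,G|\neq1$.}

Suppose $|x_n,G|=1$ and let $0\leq t\leq T$. By convexity, $|v(t_n-t),G|\leq2$. The distance to $G$ does not increase in the direction $\theta$, so $|v(t_n+t),G|\leq1+t|\xi-\theta|\leq2$. This contradicts \eqref{eq_gap}.

\smallskip
Parametrize $\zeta\xi$ by arclength as $\theta(s)$, $0\leq s\leq a$. Let $I$ be the set of $s$ for which some $G\in\cF$ satisfies
\[\theta(s)\in\geo G,\qquad|x,G|\leq|x,G_0|+s,\qquad|x_n,G|\geq1.\]
It is closed and contains $0$.

\smallskip
\noindent{\em Claim 2: $a\in I$.}

Suppose $s=\max I<a$, with corresponding flat $G$, and put $\theta=\theta(s)$. By Claim~1, $|x_n,G|>1$. Let $c\subset G$ be the line asymptotic to $\theta$ such that $c(0)$ is the point of $G$ nearest to $x$. For $S>0$, apply Lemma~\ref{lem_est} to the flat $F$, to points $\theta_j=\theta(s+\varphi_j)$ with $\varphi_j\downarrow0$, and to lines $c_j$ through $z_j=c(-S)$. With $S_j=S$ we obtain flats $G_j$ such that $|c(0),G_j|=o(\varphi_j)$. For large $j$ they satisfy the first two conditions at $s+\varphi_j$, so they violate the third. Their limit is a flat of $\cF$ which contains $c([-S,\infty))$ and has distance at most $1$ from $x_n$. Letting $S\to\infty$, we get a flat of $\cF$ which contains $c$ and differs from $G$. But $\theta$ is not singular.

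\smallskip
By Claim~2, for every large $n$ there is a $k$-flat with $\xi$ at infinity, at distance at most $\rho$ from $x$ and at least $1$ from $x_n$. It has distance at least $1$ from all of $v([0,t_n])$. A limit as $n\to\infty$ contradicts Lemma~\ref{lem_F}(2).
\end{proof}

\section{Walls and reflections}\label{sec_wall}

We keep the setting of Section~\ref{sec_gen}. Our aim is to find an arc to which Proposition~\ref{prop_angle} applies.

\subsection{Transport between parallel sets}
For $\theta\in\geo X$ consider the pseudometric $d_\theta(y,z)=\lim_{t\to\infty}|\Phi_\theta^ty,\Phi_\theta^tz|$, and let $X^\theta$ be the associated complete metric space; compare \cite[Section~2.1.3]{Le}. It is CAT(0): the four-point condition passes to the limit, and approximate midpoints exist because $\Phi^t_\theta$ is onto. For each line $c$ asymptotic to $\theta$, the parallel set $P(c)$ embeds isometrically in $X^\theta$ as a closed convex subset.

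\begin{lem}\label{lem_hor}
Let $G\in\cF$, let $\theta,w\in\geo G$ be orthogonal, and let $c$ be any line asymptotic to $\theta$. Then some flat $c\subset G'\in\cF$ has an ideal point $w'$ orthogonal to $\theta$ which coincides with $w$ in $\geo X^\theta$.
\end{lem}

\begin{proof}
Apply Lemma~\ref{lem_est} to $\theta_j=\cos\varphi_j\,\theta+\sin\varphi_j\,w$ and lines $c_j\to c$ given by (P3). Let $G'$ be a limit of the parametrized flats $G_j$, and let $w'$ correspond to $w$. Fix $o\in G$ and $\la>0$, and put $z_j=c_j(0)+\la w\in G_j$ and $S_j=\la\cot\varphi_j$. The points $z_j+S_j\theta$ and $\Phi_\theta^{S_j}(o+\la w)$ lie at the same distance along the rays from $c_j(0)$ and from $o$ to $\theta_j$. So they are at most $|c_j(0),o|$ apart. Lemma~\ref{lem_est} now gives $d_\theta(c(0)+\la w',o+\la w)\leq|c(0),o|$, for every $\la$.
\end{proof}

\subsection{Walls}
Let $V\subset F$ be a linear hyperplane with $\xi\notin V$. Write $F=V\times E$, where $E\subset CS(V)$ is a line with ends $w^\pm$ and $\xi$ points to the side of $w^+$. Let $\pr:CS(V)\to E$ be the nearest point projection. We call $p\in E$ a {\em neck} if $\pr^{-1}(p)\subset B_1(p)$.

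\begin{lem}\label{lem_neck}
Arbitrarily far towards either end, $E$ contains arbitrarily long intervals of necks.
\end{lem}

\begin{proof}
By Lemma~\ref{lem_count} and since $k\geq2$, there is $u\in\geo F$ whose angle with every hyperplane of the form $V(y)$ differs from the angle between $\xi$ and $V$. Apply Lemma~\ref{lem_F}(1) to the line $\R u\subset F$, with $t_n\to\infty$ or $t_n\to-\infty$. We may assume that the directions of $\ga_nV$ converge to a hyperplane $V'\subset F$. By the choice of $u$ it is not of the form $V(y)$, so $P(V')=F$. Hence, for each $R$ and all large $n$, no point of $P(V)\cap B_R(v(t_n))$ has distance $1$ from $F$. The lemma follows.
\end{proof}

A {\em wall} is a non-affine function $h=b_w|_F$ with $w\in\geo X$, taken up to constants, which is invariant under the translations of a hyperplane $V$. We call $V$ its {\em direction}. Every line of $V$ then bounds a flat half-plane containing rays to $w$ perpendicular to the line. So $w\in\geo CS(V)\setminus\geo F$. For $y\notin F$ on the ray $xw$ we have $V(y)=V$; in particular $\xi\notin V$.

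\begin{lem}\label{lem_tripod}
Let $V$ be a hyperplane with $\xi\notin V$ and let $w\in\geo CS(V)\setminus\{w^\pm\}$. Then $CS(V)$ contains lines $E^\pm$ from $w$ to $w^\pm$. The flats $F^\pm=V\times E^\pm$ belong to $\cF$ and satisfy $P(F^\pm)=F^\pm$. The function $h=b_w|_F$ is a wall, and in the coordinate $t$ of $E$ the limits $C^\pm=\lim_{t\to\pm\infty}(h(t)-|t|)$ are finite.
\end{lem}

\begin{proof}
The ray $xw$ has bounded projection to $E$, since otherwise it would pass within distance $1$ of a diverging sequence of necks. So the segments from far points of this ray to far points of $E$ pass within distance $1$ of a fixed neck. They subconverge to lines $E^\pm$. As $\pm\xi\in\geo F^\pm$, Lemma~\ref{lem_F}(2) gives the statements on $F^\pm$ and shows that $|E(t),E^\pm|\to0$ as $t\to\pm\infty$. Since $b_w$ has slope $1$ along $E^\pm$, the limits $C^\pm$ are finite.
\end{proof}

Thus a wall $h$ determines the reflection $r_h(z,t):=(z,C^--C^+-t)$ of $F=V\times E$. It is the composition of three isometries
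\begin{equation}\label{eq_three}
F\longrightarrow F^+\longrightarrow F^-\longrightarrow F.
\end{equation}
Each is the identity on $V$ and matches two asymptotic lines of $CS(V)$ by the Busemann function of their common end.

\begin{lem}\label{lem_refl}
If $h,h'$ are walls with different directions $V,V'$, then $h'\circ r_h$ is a wall.
\end{lem}

\begin{proof}
For a line $c\subset G\in\cF$, consider all flats of $\cF$ which contain a parallel of $c$, and all their ideal points $w$ orthogonal to $c$. Let $\cH(G,c)$ be the set of the functions $b_w|_G$, up to constants. Choose a line $c\subset V'$ not parallel to $V$. By Lemma~\ref{lem_tripod}, $h'\in\cH(F,c)$. So it suffices to show that each isometry $\tau:G\to G'$ in \eqref{eq_three} carries $\cH(G,c)$ into $\cH(G',\tau c)$ whenever $c\subset G$ is not parallel to $V$.

The lines $c$ and $\tau c$ have a common end $\theta$. For $z,z'\in G$ we have $d_\theta(z,\tau z')^2=|z,z'|^2+d^2$, where $d$ is the asymptotic distance of the two matched lines. So in $X^\theta$ the flats $G,G'$ are parallel and $\tau$ is the nearest point map. The distance to $P(c)$ is bounded, hence constant, on $G'$. Thus the projection $X^\theta\to P(c)$ maps $G'$ onto a parallel flat. This flat is $G$, because $P(G)=G$. So the projection restricts to $\tau^{-1}$ on $G'$. Likewise, the projection onto $P(\tau c)$ restricts to $\tau$ on $G$.

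Let $w$ define an element of $\cH(G,c)$. By Lemma~\ref{lem_hor}, it coincides in $\geo X^\theta$ with a point $w'$ defining an element of $\cH(G',\tau c)$. Let $b$ be the Busemann function of $X^\theta$ at this point. Its center lies at infinity of both $P(c)$ and $P(\tau c)$, so neither projection increases $b$. Hence $b\circ\tau=b$ on $G$. Up to constants, $b$ restricts to $b_w$ on $G$ and to $b_{w'}$ on $G'$.
\end{proof}

\begin{prop}\label{prop_fin}
Only finitely many hyperplanes are directions of walls.
\end{prop}

\begin{proof}
Otherwise there is a sequence of walls $h_i$ whose directions $V_i$ are pairwise distinct and non-orthogonal. Let $W$ be the group generated by the reflections $r_i=r_{h_i}$.

The group $W$ preserves the set of walls. Indeed, by Lemma~\ref{lem_refl} we only have to consider $h\circ r_i$ for a wall $h$ of direction $V_i$. Choose $j\neq i$. Then $s=r_ir_jr_i$ is the reflection of the wall $h_j\circ r_i$, and $h\circ r_i=((h\circ r_j)\circ r_i)\circ s$. If $\alpha$ is the angle from $V_i$ to $V_j$, then in these three steps directions at angles $0,2\alpha,-2\alpha$ are reflected in mirrors at angles $\alpha,0,-\alpha$. So Lemma~\ref{lem_refl} applies each time.

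We claim that $W$ is discrete. Suppose that $g_n\to\operatorname{id}$ in $W\setminus\{\operatorname{id}\}$, and fix $i$. Write $h_i\circ g_n^{-1}=b_{w_n}|_F$. Along a subsequence $w_n\to w$ with $b_w|_F=h_i$. Choose $y\notin F$ on $xw$ and points $y_n\to y$ on $xw_n$. Then $V(y)=V_i$, and $V(y_n)$ is the image of $V_i$ under the linear part of $g_n$. By Lemma~\ref{lem_count}, this linear part eventually fixes the normal of $V_i$.

Finitely many of these normals span the same space $N$ as all of them, and $W$ moves points only along $N$. So some $g=g_n$ is a translation by a non-zero vector of $N$, which is transverse to some $V_i$. The walls $h_i\circ g^m$, $m\in\Z$, have minimum points along an arithmetic progression in the corresponding line $E$. But a minimum point $p$ of a function $b_w|_E$ is not a neck, since the ray $pw$ lies in $\pr^{-1}(p)$. This contradicts Lemma~\ref{lem_neck}.

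The mirrors of a discrete Euclidean reflection group have only finitely many directions \cite[Chapter~V, \S3.6, Theorem~3]{Bo}. This contradicts the choice of the $h_i$.
\end{proof}

\begin{prop}\label{prop_pair}
There is a flat pair of distinct points in $\geo X$.
\end{prop}

\begin{proof}
Consider the subspaces $V(y)$ of codimension at least $2$ and the intersections of two different hyperplanes of the form $V(y)$. They form a countable family, and none contains $\xi$. So there is an arc $\zeta\xi\subset\geo F$ which avoids all of them. By Proposition~\ref{prop_fin} we can shorten it so that it also avoids all directions of walls and has length at most $1/T$. By Proposition~\ref{prop_angle} it remains to show that no $\theta\in\zeta\xi$ is singular.

First, $F$ is the only flat of $\cF$ containing the line $\R\theta$. For let $G$ be another one. Every $y\in G\setminus F$ has $\theta\in V(y)$. By the choice of the arc, $V(y)$ is a hyperplane $V$ independent of $y$. Thus $G\subset P(V)$, and $CS(V)$ has an ideal point other than $w^\pm$. By Lemma~\ref{lem_tripod}, $V$ is the direction of a wall, which we excluded.

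Now let $G\in\cF$ be any flat with $\theta\in\geo G$. By Lemma~\ref{lem_hor}, the $(k-2)$-sphere of $\geo G$ orthogonal to $\theta$ is contained, in $\geo X^\theta$, in the corresponding sphere of $F$. So the two spheres are equal. Consequently two such flats which contain the same line $c$ asymptotic to $\theta$ coincide in $P(c)\subset X^\theta$.
\end{proof}

\section{Proofs of the main result and its applications}\label{sec_main}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Assume that $X$ is not a product. Then $\tits X$ is not a join, by (P5). By Lemma~\ref{lem_f}, Proposition~\ref{prop_gc} and Theorem~\ref{thm_LL}(1), it is a spherical building of positive dimension. Not being a join, it is irreducible and has a thick building structure \cite[Sections~3.3 and~3.7]{KL}. Theorem~\ref{thm_LL}(2) finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
For $X=\R$ use (D3). Otherwise we may assume that $X$ has no factor $\R$. By (D2), Lemma~\ref{lem_tri} applies. A set $A$ as in that lemma is symmetric by the duality condition, and then Theorem~\ref{thmA} applies. So we may assume that $\Ga$ acts minimally on $\geo X$. If the number $k$ of \cite{OR} is $1$, there is a rank 1 line and we are done by (D3).

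Suppose $k\geq2$. By Proposition~\ref{prop_pair} there is a flat segment of some length $\ell\in(0,\pi)$. The midpoints of such segments form a closed invariant set, hence all of $\geo X$. On the other hand, no Busemann function is affine, as $X$ has no factor $\R$. By compactness there are finitely many segments $y_iz_i\subset X$ with midpoints $m_i$ such that the continuous function
\[\mu(\eta):=\sum_i\big(b_\eta(y_i)+b_\eta(z_i)-2b_\eta(m_i)\big)\]
is positive on $\geo X$. Let $\eta$ minimize $\mu$. It is the midpoint of a flat segment $\eta^-\eta^+$ of length $\ell$, and Lemma~\ref{lem_cell}(1) gives
\[\mu(\eta)=\frac{\mu(\eta^-)+\mu(\eta^+)}{2\cos(\ell/2)}>\mu(\eta),\]
a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmC}]
A product decomposition of $X$ has at most $\dim\Si_xX+1$ non-trivial factors. So $X$ is a finite product of irreducible Hadamard spaces. Their isometry groups satisfy the duality condition \cite[Remark~III.1.10]{Ba}, and we apply Theorem~\ref{thmB} to each factor.
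\end{proof}

For Theorem~\ref{thmD} we need one more source of symmetric sets.

\begin{lem}\label{lem_coc}
Let $\Ga$ be cocompact and let $A\subset\geo X$ be non-empty, closed and invariant, with $D(m)\subset A$ for all $m\in A$. Then $A$ is symmetric.
\end{lem}

\begin{proof}
For a line $c$ put
\[a^\pm_c(t):=\max_{m\in A}\ \pm\big(b_m(c(t))-b_m(c(t+1))\big).\]
These quantities are continuous and $\Ga$-invariant. By convexity, $a_c^+$ is non-increasing and $a_c^-$ is non-decreasing. Moreover, $a^-_c(-\infty)=\max_{m\in A}\<c(-\infty),m\>$.

Suppose first that $a_c^\pm$ are constants $\alpha^\pm$. We show $\alpha^-\geq\alpha^+$; reversing $c$ then gives equality. A maximizer for $a^+_c(t)$ is one for all earlier times. So a limit of maximizers is a point $m\in A$ such that $b_m$ has constant slope $-\alpha^+$ on $c$. Either $c$ bounds a flat half-plane $H$ with $m$ at infinity, or $m$ is an end of $c$ and we put $H=c$.

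On every parallel of $c$ in $H$, the function $a^-$ tends to $\alpha^-$ at $-\infty$. We can therefore choose larger and larger balls in $H$ on which $a^-$ approaches $\alpha^-$. Translating their centers into a compact set, we obtain a limit flat $\Pi$ with a direction $e$ and a point $m_1\in A\cap\geo\Pi$ such that $\<e,m_1\>=\alpha^+$ and $a^-\equiv\alpha^-$ on all lines of $\Pi$ in the direction $e$. Take a second such limit, now along a ray to $m_1$ in $\Pi$. We get $\Pi',e',m_2$ with the same properties. The antipode $-m_2\in\geo\Pi'$ is dual to $m_1$, so it lies in $A$. Its Busemann function has slope $\alpha^+$ in the direction $e'$. Hence $\alpha^-\geq\alpha^+$.

Now let $c$ be arbitrary. On limits of translates of $c(t+\cdot)$ for $t\to\pm\infty$ both functions are constant. Therefore
\[a_c^+(-\infty)\geq a_c^+(\infty)=a_c^-(\infty)\geq a_c^-(-\infty)=a_c^+(-\infty).\]
So $a_c^+$ and $a_c^-$ are the same constant. If $c(\infty)\in A$, this constant is $1$, and then $c(-\infty)\in A$.
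\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmD}]
Apply Lemma~\ref{lem_tri}. If $\Ga$ acts minimally, then $D(\xi)=\geo X$ for all $\xi$, so the duality condition holds and Theorem~\ref{thmB} applies. If there is a non-trivial closed invariant set containing the duals of its points, then it is symmetric by Lemma~\ref{lem_coc}, and Theorem~\ref{thmA} applies. In the remaining case there is a $\Ga$-periodic rank 1 geodesic.
\end{proof}

\end{document}
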